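\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1}\hspace{8pt}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{center}
{\Large\bf Spectral multipliers and Riesz transforms\\[1mm]
for the Stokes operator on Lipschitz domains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{5mm}
\begin{center}{\bf Abstract}\end{center}

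\begin{quote}
Let $A$ be the Stokes operator with no-slip boundary condition on a bounded Lipschitz domain $\Om\subset\RR^d$, where $d\in\{2,3\}$, and let $\PP$ be the Helmholtz projection. We prove a H\"ormander type multiplier theorem: if $\sup_{t>0}\|\varphi\,F(t\,\cdot)\|_{C^s}<\infty$ for some $s>d\,|\frac1p-\frac12|$, then $F(A)$ is bounded on $L^p_\sigma(\Om)$. This holds for all $p\in[2,\infty)$, and for all $p\in(1,2)$ such that $\PP$ is bounded on $L^p$. The order of smoothness cannot be lowered. If $\Om$ is convex or $C^{1,a}$ and $s>d/2$, then $F(A)\PP$ is of weak type $(1,1)$. On every Lipschitz domain as above, the Stokes semigroup is bounded holomorphic for the supremum norm and $\nabla A^{-1/2}\PP$ is of weak type $(1,1)$. The weak type estimates use an idea of ter Elst and Ouhabaz: a singular integral is compared with a second, freely chosen operator.
\end{quote}

\vspace{3mm}

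\section{Introduction}

Let $d\in\{2,3\}$ and let $\Om\subset\RR^d$ be a bounded connected open set with Lipschitz boundary. Set
\[
V=\{u\in H^1_0(\Om,\CC^d):\Div u=0\}
\]
and let $L^2_\sigma$ be the closure of $V$ in $L^2$. Its orthogonal complement is $\nabla H^1(\Om)$, and the orthogonal projection $\PP$ onto $L^2_\sigma$ is the Helmholtz projection. The Stokes operator $A$ is the self-adjoint operator in $L^2_\sigma$ associated with the form $(\nabla u,\nabla v)$ on $V$. We put $L^p_\sigma=L^p\cap L^2_\sigma$ if $p\in[2,\infty]$, and we let $L^p_\sigma$ be the closure of $L^2_\sigma$ in $L^p$ if $p\in(1,2)$. For $p<\infty$ the solenoidal test functions are dense in $L^p_\sigma$.

Every bounded function $F$ on $(0,\infty)$ defines a bounded operator $F(A)$ on $L^2_\sigma$, and one asks when it is bounded on $L^p_\sigma$. Fix $\varphi\in C_c^\infty(0,\infty)$ with support in $[\frac14,4]$ such that $\sum_{j\in\mathbb Z}\varphi(4^{-j}\la)=1$ for all $\la>0$. The H\"ormander condition of order $s$ is
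\[
\|F\|_{(s)}:=\sup_{t>0}\|\varphi\,F(t\,\cdot)\|_{C^s}<\infty .
\]
For operators with Gaussian heat kernel bounds, such as the Dirichlet Laplacian, this condition with $s>d/2$ gives weak type $(1,1)$; see Duong--Ouhabaz--Sikora \cite{DOS}. Kunstmann and Uhl \cite{KU} proved an $L^p$ multiplier theorem for the Stokes operator with Hodge boundary conditions, which is the restriction of a local operator. With the no-slip condition the pressure makes $A$ non-local and Gaussian bounds fail. On a half-space the semigroup is not even bounded on $L^1$ (see \cite{DHP}).

The existing $L^p$-theory of $A$ deals with holomorphic $F$. For smooth domains, Giga \cite{Gig} proved holomorphy of the semigroup, and Noll and Saal \cite{NS} obtained a bounded $H^\infty$-calculus. For Lipschitz domains in $\RR^3$, Shen \cite{She} proved the resolvent estimate for $\frac32-\eps<p<3+\eps$, as conjectured by Taylor. In this range Kunstmann and Weis \cite{KW} established the $H^\infty$-calculus, and Tolksdorf \cite{Tol} identified the domain of $A^{1/2}$. The planar case is treated in \cite{GT}. Holomorphy for the supremum norm is due to Abe and Giga \cite{AG} for $C^3$-domains, and to Geng and Shen \cite{GS2} for $C^1$-domains and for Lipschitz domains in the plane.

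A holomorphic calculus contains no compactly supported functions. It gives neither summability of the expansion in Stokes eigenfunctions nor a dyadic spectral decomposition in $L^p$; see \cite{FHR} for the role of eigenfunction approximations in fluid mechanics. To the best of our knowledge, a multiplier theorem of finite order for $A$ has been open even for general smooth bounded domains. We prove such a theorem on Lipschitz domains, with the Euclidean order. Our main results are as follows.

\begin{theorem}\label{thA}
Let $p\in(1,\infty)$ and $s>d\,|\frac1p-\frac12|$. If $p<2$, suppose that $\PP$ is bounded on $L^p$. Then there is a $C>0$ such that
\[
\|F(A)f\|_p\le C\,\|F\|_{(s)}\,\|f\|_p
\]
for all $F$ with $\|F\|_{(s)}<\infty$ and all $f\in L^2_\sigma\cap L^p$.
\end{theorem}

\begin{theorem}\label{thB}
Let $s>d/2$. Then there is a $C>0$ such that
\[
\|e^{-\tau A}F(\tau A)f\|_\infty\le C\,\|F\|_{C^s}\,\|f\|_\infty
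\]
for all $\tau>0$, $F\in C^s([0,\infty))$ and $f\in L^\infty_\sigma$. In particular,
$\|e^{-zA}f\|_\infty\le C(|z|/\operatorname{Re}z)^s\|f\|_\infty$ whenever $\operatorname{Re}z>0$.
\end{theorem}

\begin{theorem}\label{thC}
{\rm (a)} If $\Om$ is convex, or of class $C^{1,a}$ for some $a>0$, and $s>d/2$, then $F(A)\PP$ is of weak type $(1,1)$ with norm at most $C\|F\|_{(s)}$.

{\rm (b)} For every $\Om$ the Riesz transform $\nabla A^{-1/2}\PP$ is of weak type $(1,1)$ and bounded on $L^p$ for all $p\in(1,2]$.
\end{theorem}

The assumption on $\PP$ in Theorem~\ref{thA} always holds for $p\ge\frac32$ if $d=3$ and for $p\ge\frac43$ if $d=2$ (see \cite{FMM}, \cite{Mit}). It holds for all $p$ if $\Om$ is convex \cite{GS1}. No such assumption is needed for $p>2$, although $\PP$ may be unbounded on $L^p$. Here it matters that $f$ is solenoidal. A resolvent estimate for \emph{all} $f\in L^p$ forces $\PP$ to be bounded, since $\la(\la+A)^{-1}\PP f\to\PP f$ as $\la\to\infty$, and it can fail for large $p$ (cf.\ \cite{Deu}). As far as we know, for Lipschitz domains in $\RR^3$ Theorem~\ref{thB}, and Theorem~\ref{thA} with large $p$, are new already for the semigroup.

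We next describe the method. Duong and McIntosh \cite{DM} show that an operator $T$ is of weak type $(1,1)$ by comparing it with $TA_t$, where $A_t$ regularizes at scale $t$. This is ill suited to $T=F(A)\PP$. However thin a boundary layer is, it drives a potential flow whose decay is not integrable, and regularizing the input does not reproduce this flow. In their work on degenerate operators, ter Elst and Ouhabaz \cite{EO} observed that one may compare $T$ with $SA_t$ instead, where $S$ is \emph{any} operator which is bounded on some $L^p$. A factor without good kernel bounds can thus be put into $S$. We follow this idea and take $S=\PP$, whatever $F$ is. Section~\ref{Scrit} contains the form of their criterion that we need.

This choice calls for a factorization
\begin{equation}\label{fact}
F(A)\PP=\PP K_F
\end{equation}
in which the dyadic pieces of $K_F$ have integrable decay. We construct it on every Lipschitz domain, and Theorem~\ref{thA} follows from it too. The point is that the gradient of the velocity decays faster than the velocity. In Section~\ref{Soff} we show that the operator $D_t=t^2\nabla(I+t^2A)^{-1}\nabla^*$, which acts on matrix fields, has integrable decay and a functional calculus of order $d/2$. The decay comes from a comparison with the Neumann problem at scales larger than $t$, in the spirit of Avellaneda--Lin \cite{AL}. Large scale estimates for the pressure are also central in \cite{GS2}. In Section~\ref{Smult} we return from $D_t$ to $A$ and prove \eqref{fact}. Theorem~\ref{thC} is proved in Section~\ref{Sweak}.

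\smallskip
\noindent{\bf Notation.}
After a dilation we assume that $\operatorname{diam}\Om<1$, so that $A\ge I$. We write $\Om(x,r)=\Om\cap B(x,r)$ and $\delta(x)=\dist(x,\partial\Om)$. If $E\subset\Om$, then $E^r=\{x\in\Om:\dist(x,E)<r\}$ and $\|f\|_E=\|f\|_{L^2(E)}$, and $f_E$ is the mean of $f$ over $E$. Functions on $\Om$ take values in finite dimensional Hilbert spaces and are extended by zero. We set $(\nabla u)_{ik}=\partial_ku_i$ and take the divergence of a matrix field row by row. The conjugate exponent of $p$ is $p'$. We may assume that $s$ is not an integer, and $C^s$ is the usual H\"older space of bounded functions. The letter $C$ stands for constants which depend only on $\Om$, $\varphi$ and the exponents.

\section{Singular integral operators}\label{Scrit}

The next theorem is a variant of \cite[Theorem~2.1]{EO}. The function $a$ takes the place of $A_tb$. It may depend on the ball, and it is needed only if $b$ has mean zero. We have no use for the integrable error term allowed in \cite{EO}.

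\begin{theorem}\label{crit}
Let $p\in(1,2]$, $\eta>d/p'$ and $W>0$. Let $T$ be a bounded operator on $L^2$ and $S$ a bounded operator on $L^p$. Suppose that for all $y\in\Om$, $r\in(0,1]$ and $b\in L^2$ supported in $\Om(y,r)$ with $\int b=0$ there is an $a\in L^p$ such that
\begin{equation}\label{mol}
\big\|(1+|\cdot-y|/r)^\eta\,a\big\|_p\le W\,r^{-d/p'}\|b\|_1
\end{equation}
and $Tb=Sa$ a.e.\ on $\Om\setminus B(y,8r)$. Then
\[
\|T\|_{L^1\to L^{1,\infty}}\le C\big(\|T\|_{2\to2}+W\|S\|_{p\to p}\big).
\]
\end{theorem}

\begin{proof}
We follow \cite{EO} and \cite{Aus}. By homogeneity we may assume that $\|T\|_{2\to2}$, $\|S\|_{p\to p}$ and $W$ are at most $1$. Let $f\in L^2$ and $\la>0$. Since $|\Om|<\infty$, we may assume that $\la/\|f\|_1$ is large. One has $|\Om(y,r)|\approx r^d$ for $r\le1$, so $\Om$ is a space of homogeneous type. The Calder\'on--Zygmund decomposition \cite[Section~III.2]{CW} gives $f=g+\sum_ib_i$ in $L^2$, where $|g|\le C\la$ and each $b_i$ has mean zero and is supported in $B_i=\Om(y_i,r_i)$ with $r_i\le1$. Moreover, the $B_i$ have bounded overlap,
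\[
\|b_i\|_1\le C\la|B_i|\qquad\text{and}\qquad\sum_i|B_i|\le C\|f\|_1/\la .
\]

\step1 One has $\|Tg\|_2^2\le C\la\|g\|_1\le C\la\|f\|_1$.

\step2 Let $a_i$ correspond to $b_i$, let $\|\psi\|_{p'}=1$ and let $\mathcal M$ be the Hardy--Littlewood maximal operator. Since $\eta p'>d$, H\"older's inequality and \eqref{mol} give
\[
\int|a_i||\psi|\le C\|b_i\|_1\inf_{B_i}\big(\mathcal M|\psi|^{p'}\big)^{1/p'}
\le C\la\int_{B_i}\big(\mathcal M|\psi|^{p'}\big)^{1/p'}.
\]
The last integrand has bounded norm in $L^{p',\infty}$. Hence the sum over $i$ is at most $C\la|\bigcup_iB_i|^{1/p}$, and
\[
\Big\|\sum_i|a_i|\Big\|_p^p\le C\la^{p-1}\|f\|_1 .
\]

\step3 The set $\bigcup_iB(y_i,8r_i)$ has measure at most $C\|f\|_1/\la$, and outside it $Tf=Tg+S\sum_ia_i$. The theorem follows from Steps 1 and 2 by Chebyshev's inequality.
\end{proof}

\section{Off-diagonal estimates for the Stokes resolvent}\label{Soff}

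Let $t\in(0,1]$. Let $\Pi_t$ be the orthogonal projection of $L^2(\Om,\CC^d)\oplus L^2(\Om,\CC^{d\times d})$ onto $\{(v,t\nabla v):v\in V\}$. If $\Pi_t(f,G)=(u,t\nabla u)$, then we call $u$ the \emph{solution with data} $(f,G)$. It is the element of $V$ such that
\begin{equation}\label{stokes}
u+\nabla\pi=f+t\Div(t\nabla u-G)
\end{equation}
for a pressure $\pi\in L^2$, which we take with mean zero. We write
\[
\En(u;E)=\big(\|u\|_E^2+t^2\|\nabla u\|_E^2\big)^{1/2}.
\]
With $R_t=(I+t^2A)^{-1}\PP$ and $Q_t=t\nabla R_t$ one has
\[
\Pi_t=\begin{pmatrix}R_t&Q_t^*\\ Q_t&D_t\end{pmatrix}.
\]
This defines $D_t$, and $0\le D_t\le I$. The identity $\Pi_t^2=\Pi_t$ reads
\begin{equation}\label{alg}
Q_t^*Q_t=R_t-R_t^2,\qquad Q_tR_t=(I-D_t)Q_t,\qquad Q_tQ_t^*=D_t-D_t^2 .
\end{equation}

We call $h\in H^1(\Om(x,r))$ a \emph{Neumann solution in} $B(x,r)$ if $\int_\Om\nabla h\cdot\nabla\psi=0$ for all $\psi\in C_c^\infty(B(x,r))$. The following facts on Lipschitz domains are known.

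\begin{itemize}
\item[(F1)] There is a $\kappa\ge1$ such that for all $x\in\Om$ and $r>0$ there is a Lipschitz domain $U=U(x,r)$, with $\Om(x,r)\subset U\subset\Om(x,\kappa r)$, which has two properties. First, $\|v-v_U\|_U\le Cr\|\nabla v\|_U$ for all $v\in H^1(U)$. Secondly, every $g\in L^2(U)$ with mean zero equals $\Div z$ for some $z\in H^1_0(U)$ with $r^{-1}\|z\|_U+\|\nabla z\|_U\le C\|g\|_U$. One takes a ball, the part of a coordinate cylinder above the boundary, or $\Om$ itself; see \cite[Section~III.3]{Gal}. By duality, if $\pi\in L^2(U)$ and $\nabla\pi=g+\Div H$, then
\begin{equation}\label{necas}
\|\pi-\pi_U\|_U\le C\big(r\|g\|_U+\|H\|_U\big).
\end{equation}

\item[(F2)] For all $x$, $\rho$ and $r$ one has $|B(x,\rho)\cap\{\delta<r\}|\le Cr\rho^{d-1}$. Hardy's inequality $\|v/\delta\|_2\le C\|\nabla v\|_2$ holds on $H^1_0$, and the trace inequality $\|v\|_{\{\delta<r\}}^2\le Cr\|v\|_2\|v\|_{H^1}$ holds on $H^1(\Om)$.

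\item[(F3)] There is an $\alpha\in(0,\frac12]$ such that, with $\beta=\frac d2-1+\alpha$, every Neumann solution in $B(x,\rho)$ satisfies
\[
\|\nabla h\|_{\Om(x,r)}\le C(r/\rho)^{\beta+\alpha}\|\nabla h\|_{\Om(x,\rho)}\qquad(x\in\Om,\ 0<r\le\rho).
\]
This is the De Giorgi--Nash theorem, after flattening and reflection, combined with Caccioppoli's inequality.

\item[(F4)] If $\nu\in(0,\frac12)$, then $\PP$ maps $H^\nu(\Om)$ continuously into $D(A^{\nu/2})$. Indeed, $\PP$ is bounded on $H^\nu$ and $D(A^{\nu/2})=H^\nu\cap L^2_\sigma$; see \cite{MM} and \cite{FMM}.

\item[(F5)] There is a $q\in(d,6]$ such that
\[
\|\nabla v\|_q\le C\big(\|-\Delta v+\nabla\pi\|_{W^{-1,q}}+\|\Div v\|_q\big)
\]
for all $v\in H^1_0$ and $\pi\in L^2$ for which the right hand side is finite; see \cite{BS} and \cite{MW}. We set $\mu=1-d/q$.
\end{itemize}
The restriction $d\le3$ enters only through (F5), which is used in Lemma~\ref{rep}.

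Fix $s>d/2$. Choose $\nu\in(\frac12-\frac\alpha2,\frac12)$ and $0<\eps<\min(\frac\alpha2,\mu)$ such that
\[
\gamma:=\frac{d/2+\eps}{2\nu}<s .
\]
For $r>0$ let $\Lambda_r$ be a maximal $r$-separated subset of $\Om$. Let $(\zeta_{r,x})_{x\in\Lambda_r}$ be a smooth non-negative partition of unity on $\Om$ such that $\zeta_{r,x}$ is supported in $B(x,2r)$, has Lipschitz constant at most $C/r$ and satisfies $|\nabla^2\zeta_{r,x}|\le C/r^2$. For $y\in\Om$ define
\[
\|g\|_{X(r,y)}=\sum_{x\in\Lambda_r}(1+|x-y|/r)^\eps\,\|\zeta_{r,x}\,g\|_2 .
\]
If $t\le r$ and $p\in[1,2]$, then H\"older's inequality gives
\begin{gather}
C^{-1}\|g\|_{X(r,y)}\le\|g\|_{X(t,y)}\le C(r/t)^{d/2+\eps}\|g\|_{X(r,y)},\label{Xscale}\\
\big\|(1+|\cdot-y|/t)^\eps g\big\|_p\le C\,t^{d/p-d/2}\|g\|_{X(t,y)}.\label{XLp}
\end{gather}
This section is devoted to the following theorem.

\begin{theorem}\label{thD}
For all $t\in(0,1]$ and $y\in\Om$ one has
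\[
\|Q_tf\|_{X(t,y)}\le C\|f\|_{X(t,y)}\quad\text{and}\quad\|D_tG\|_{X(t,y)}\le C\|G\|_{X(t,y)} .
\]
If $\phi\in C^s$ is supported in $[\frac15,\frac45]$, then
\[
\|\phi(D_t)G\|_{X(t,y)}\le C\|\phi\|_{C^s}\|G\|_{X(t,y)} .
\]
\end{theorem}

In the lemmas below $u$ is the solution with data $(f,G)$. Set $\kappa_1=2+2\kappa$ and $\kappa_2=3\kappa+\kappa_1$. The first lemma says that, modulo a gradient, $u$ is controlled locally by the data and by $t\nabla u$.

\begin{lemma}\label{lift}
There is a $\pi^\sharp\in H^2(\Om)$, depending linearly on $(f,G)$, such that
\[
m=u+\nabla\pi^\sharp\qquad\text{and}\qquad\Phi=t\nabla u-G+t^{-1}(\pi^\sharp-\pi)I
\]
satisfy $\PP m=u$ and $m=f+t\Div\Phi$, and such that
\[
\|m\|_E+t\|\nabla m\|_E+\|\Phi\|_E+t^{-1}\|\pi^\sharp-\pi\|_E\le C\,\|e\|_{E^{\kappa_1t}}
\]
for all measurable $E\subset\Om$, where $e=|f|+|G|+t|\nabla u|$.
\end{lemma}

\begin{proof}
For $x\in\Lambda_t$ write $\zeta_x=\zeta_{t,x}$ and $U_x=U(x,2t)$, and let $u_x$ be the mean of $u$ over $U_x$. Let $\ell_x$ be the affine function with gradient $-u_x$ which has the same mean over $U_x$ as $\pi$. By \eqref{stokes},
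\[
\nabla(\pi-\ell_x)=f-(u-u_x)+t\Div(t\nabla u-G).
\]
So (F1) gives $\|u-u_x\|_{U_x}+t^{-1}\|\pi-\ell_x\|_{U_x}\le C\|e\|_{U_x}$. Set $\pi^\sharp=\sum_x\zeta_x\ell_x$. Since $\sum_x\zeta_x=1$, one has $\pi^\sharp-\pi=\sum_x\zeta_x(\ell_x-\pi)$ and
\begin{align*}
m&=\sum_x\big(\zeta_x(u-u_x)+(\ell_x-\pi)\nabla\zeta_x\big),\\
\nabla m&=\nabla u+\sum_x\big((\ell_x-\pi)\nabla^2\zeta_x+\nabla\zeta_x\otimes(u-u_x)+(u-u_x)\otimes\nabla\zeta_x\big).
\end{align*}
The estimate follows because the $U_x$ have bounded overlap. Finally, $\PP\nabla\pi^\sharp=0$, and $m=f+t\Div\Phi$ is a restatement of \eqref{stokes}.
\end{proof}

Away from the data, $t\nabla u$ is smaller than $u$ and concentrates near the boundary.

\begin{lemma}\label{gain}
Let $x\in\Om$ and $\rho\ge t$. Suppose that the data vanish on $\Om(x,\kappa_2\rho)$. Set $\omega=t+\min(\delta,\rho)$ and $\En=\En(u;\Om(x,\kappa_2\rho))$. Then
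\[
\|\omega^{1-\nu}\nabla u\|_{\Om(x,\rho)}\le C\rho^{-\nu}\En .
\]
In particular, $t\|\nabla u\|_{\Om(x,\rho)}\le C(t/\rho)^\nu\En$.
\end{lemma}

\begin{proof}
We may assume that $\rho\le1$, since otherwise $u=0$.

\step1 Let $\chi\in C_c^\infty(B(x,3\rho))$ be a standard cut-off function which equals $1$ on $B(x,2\rho)$, and let $U=U(x,3\rho)$. By (F1) there is a $z\in H^1_0(U)$ with $\Div z=\nabla\chi\cdot u$ and $\|z\|_2+\rho\|\nabla z\|_2\le C\En$. Then $\chi u-z\in V$. Let $c$ be the mean of $\pi^\sharp$ over $U$. Testing \eqref{stokes} with $\chi v$, where $v\in V$, we find that $\chi u-z$ is the solution with data $(f_1+f_2,G_2)$, where
\begin{gather*}
f_1=(\pi^\sharp-c)\nabla\chi-z,\qquad f_2=(\pi-\pi^\sharp)\nabla\chi-t^2(\nabla u)\nabla\chi,\\
G_2=t(u\otimes\nabla\chi-\nabla z).
\end{gather*}
Lemma~\ref{lift} gives $\|\nabla\pi^\sharp\|_U+t^{-1}\|\pi-\pi^\sharp\|_U\le C\En$. Hence
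\[
\|f_1\|_2+\rho\|\nabla f_1\|_2\le C\En\qquad\text{and}\qquad\|f_2\|_2+\|G_2\|_2\le C(t/\rho)\En .
\]
Write $\chi u-z=u_1+u_2$ with $u_1=R_tf_1$. By the spectral theorem and (F4),
\[
\|A^{\nu/2}u_1\|_2+t^{1-\nu}\|\nabla u_1\|_2\le2\|A^{\nu/2}\PP f_1\|_2\le C\|f_1\|_2^{1-\nu}\|f_1\|_{H^1}^\nu\le C\rho^{-\nu}\En .
\]
The same bound holds for $u_2$, because $\En(u_2;\Om)\le C(t/\rho)\En$. Interpolation of Hardy's inequality gives $\|\delta^{-\nu}v\|_2\le C\|A^{\nu/2}v\|_2$ for $v\in V$, and also $\|\delta^{-\nu}z\|_2\le C\rho^{-\nu}\En$. Therefore
\begin{equation}\label{gain1}
\|\delta^{-\nu}u\|_{\Om(x,2\rho)}+t^{1-\nu}\|\nabla u\|_{\Om(x,2\rho)}\le C\rho^{-\nu}\En .
\end{equation}
This takes care of the part of $\Om(x,\rho)$ where $\delta\le t$.

\step2 Let $x'\in\Om(x,\rho)$ with $\delta(x')>t$. Set $r=\frac18\min(\delta(x'),\rho)\ge t/8$ and $B=B(x',r)$. The pressure is harmonic in $4B$, and $\|\pi-\pi_{4B}\|_{4B}\le Cr\,\En(u;4B)$ by \eqref{necas} on a ball. Thus $\|\nabla\pi\|_{2B}+r\|\nabla^2\pi\|_{2B}\le C\En(u;4B)$. The field $w=u+\nabla\pi$ satisfies $w-t^2\Delta w=0$ in $4B$, so $r\|\nabla w\|_B\le C\|w\|_{2B}$ by Caccioppoli's inequality. Consequently $r\|\nabla u\|_B\le C\En(u;4B)$, which implies that
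\[
\|\omega^{1-\nu}\nabla u\|_B\le C\big(\|(\delta^{-\nu}+\rho^{-\nu})u\|_{4B}+t^{1-\nu}\|\nabla u\|_{4B}\big).
\]
Cover $\Om(x,\rho)\cap\{\delta>t\}$ by such balls in such a way that the balls $4B\subset\Om(x,2\rho)$ have bounded overlap. Then sum the squares and use \eqref{gain1}.
\end{proof}

\begin{lemma}\label{morrey}
Let $x\in\Om$ and $t\le r\le\rho$. If the data vanish on $\Om(x,\rho)$, then
\[
\En(u;\Om(x,r))\le C(r/\rho)^\beta\,\En(u;\Om(x,\rho)).
\]
\end{lemma}

\begin{proof}
Write $\En(r)=\En(u;\Om(x,r))$. We claim that
\begin{equation}\label{camp}
\En(r_1)\le C_1\big((r_1/r_2)^{\beta+\alpha}+(t/r_2)^\nu\big)\En(r_2)\qquad(0<r_1\le r_2\le\rho).
\end{equation}
Let $r_3=r_2/(\kappa_2(\kappa+\kappa_1))$. The claim is trivial unless $r_1\le r_3$ and $t\le r_3$. In that case let $U=U(x,r_3)$ and let $\nabla h$ be the orthogonal projection of $u|_U$ onto $\nabla H^1(U)$. Since $u\in V$, the function $h$ is a Neumann solution in $B(x,r_3)$. Moreover, $\|\nabla h\|_U\le\|u\|_U$ and $\|u-\nabla h\|_U\le\|u+\nabla\pi^\sharp\|_U$. So Lemmas~\ref{lift} and~\ref{gain} give
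\[
\|u-\nabla h\|_U+t\|\nabla u\|_U\le Ct\|\nabla u\|_{\Om(x,(\kappa+\kappa_1)r_3)}\le C(t/r_2)^\nu\En(r_2).
\]
Now \eqref{camp} follows from (F3).

Choose $\theta\in(0,1)$ with $2C_1\theta^\alpha\le1$, and then $L\ge1$ with $2C_1L^{-\nu}\le\theta^\beta$. Then $\En(\theta r_2)\le\theta^\beta\En(r_2)$ whenever $Lt\le r_2\le\rho$. The lemma is trivial if $\rho<Lr$. Otherwise $\En(r)\le\theta^{n\beta}\En(\rho)$, where $n$ is maximal with $\theta^n\rho\ge Lr$.
\end{proof}

The exponent $\beta$ is far too small to give integrable decay in $\Om$. It is large enough for $\nabla u$, which in effect has to be summed only along the boundary.

\begin{lemma}\label{tail}
Let $r\ge t$ and $x\in\Om$. If the data are supported in $\Om(x,2r)$, then
\[
\sum_{\substack{x'\in\Lambda_r\\ |x'-x|\ge8\kappa_2r}}\Big(\frac{|x'-x|}r\Big)^\eps\,t\|\nabla u\|_{\Om(x',2r)}
\le C\Big(\frac tr\Big)^\nu\|f\|_2+C\Big(\frac tr\Big)^{2\nu}\|G\|_2 .
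\]
\end{lemma}

\begin{proof}
Set $M=\|f\|_2+(t/r)^\nu\|G\|_2$ and let $\rho\ge4\kappa_2r$. Let $u'$ be the solution with data $(f',G')$ of norm $1$ which vanish on $\Om(x,\rho)$. By Lemmas~\ref{gain} and~\ref{morrey},
\[
|(f,u')+(G,t\nabla u')|\le CM\,\En(u';\Om(x,2\kappa_2r))\le CM(r/\rho)^\beta .
\]
Since $\Pi_t$ is self-adjoint, this means that
\begin{equation}\label{far}
\En(u;\Om\setminus B(x,\rho))\le CM(r/\rho)^\beta .
\end{equation}

Let $\Gamma=\{x'\in\Lambda_r:2\rho\le|x'-x|<4\rho\}$ and $\rho'=\rho/\kappa_2\ge4r$. There is a bounded number of points $z\in\Gamma$ such that each set $\Om(x',2r)$ with $x'\in\Gamma$ lies in one of the sets $\Om(z,\rho')$. Moreover, $\Om(z,\kappa_2\rho')$ does not meet $B(x,\rho)$. Let $\omega_{x'}$ be the infimum of $t+\min(\delta,\rho')$ over $\Om(x',2r)$. By (F2), for every $n\ge0$ at most $C2^n(\rho/r)^{d-1}$ points of $\Gamma$ satisfy $\omega_{x'}\le2^nr$. Since $\omega_{x'}\ge t$ and $2-2\nu>1$, it follows that
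\[
\sum_{x'\in\Gamma}\omega_{x'}^{2\nu-2}\le C(\rho/r)^{d-1}t^{2\nu-2}.
\]
The Cauchy--Schwarz inequality, Lemma~\ref{gain} on the sets $\Om(z,\rho')$ and \eqref{far} now give
\[
\sum_{x'\in\Gamma}t\|\nabla u\|_{\Om(x',2r)}\le CM\Big(\frac t\rho\Big)^\nu\Big(\frac\rho r\Big)^{\frac{d-1}2-\beta}
=CM\Big(\frac tr\Big)^\nu\Big(\frac r\rho\Big)^{\nu+\alpha-\frac12}.
\]
As $\nu+\alpha-\frac12>\eps$, we can multiply by $(\rho/r)^\eps$ and sum over $\rho=2^n\kappa_2r$ with $n\ge2$.
\end{proof}

\begin{lemma}\label{comm}
If $r\ge t$ and $x\in\Lambda_r$, then $\|[\zeta_{r,x},D_t]\|_{2\to2}\le C(t/r)^{2\nu}$.
\end{lemma}

\begin{proof}
Let $E\subset\Om$ be measurable and $\rho>0$. If the data vanish on $E^\rho$, then
\[
t\|\nabla u\|_E\le C(t/\rho)^\nu\En(u;E^\rho).
\]
This is trivial for $\rho<\kappa_2t$, and otherwise it follows from Lemma~\ref{gain} by a covering. Let $\dist(E_1,E_2)\ge2\rho$. We apply the inequality to $E_1$ and its dual form to $E_2$. For $G$ supported in $E_2$ this gives
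\begin{equation}\label{sets}
\|D_tG\|_{E_1}\le C(t/\rho)^\nu\|\Pi_t(0,G)\|_{E_1^\rho}\le C(t/\rho)^{2\nu}\|G\|_2 .
\end{equation}

Write $\zeta=\zeta_{r,x}$. For a half-open dyadic interval $J\subset[0,2)$ let $P_J$ be multiplication by the indicator of $\zeta^{-1}(J)$. Let $n\ge1$. The set $[0,2)^2$ is the disjoint union of dyadic squares $J\times J'$ of two kinds. Those of the first kind have side $2^{-k}$ with $1\le k\le n$, and the closures of $J$ and $J'$ are disjoint while those of their parents meet. Those of the second kind have side $2^{-n}$, and the closures of $J$ and $J'$ meet.

For $c\in J$ one has $P_J[\zeta,D_t]P_{J'}=[\zeta-c,P_JD_tP_{J'}]$. For the first kind, $\zeta^{-1}(J)$ and $\zeta^{-1}(J')$ are at distance at least $2^{-k}r/C$, so this operator has norm at most $C2^{-k}(2^kt/r)^{2\nu}$ by \eqref{sets}. For the second kind its norm is at most $C2^{-n}$. Each interval occurs in a bounded number of squares. By orthogonality, the same bounds hold for the sum over all squares of a given kind and side. Now sum over $k$, using $2\nu<1$, and let $n\to\infty$.
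\end{proof}

\begin{proof}[Proof of Theorem~\ref{thD}]
We use commutators in amalgam spaces, as in \cite{JN} and \cite{COSY}. Since very little decay is available here, we combine them with a summation device from Peller's work on operator Lipschitz functions \cite{Pel}.

\step1 The weights $w_x=(1+|x-y|/r)^\eps$ satisfy $w_{x'}\le(1+|x'-x|/r)^\eps w_x$. Apply Lemma~\ref{tail} with $r=t$ to the data $\zeta_{t,x}(f,G)$, and bound the terms with $|x'-x|<8\kappa_2t$ by means of $\|\Pi_t\|\le1$. Summation over $x$ gives the first two estimates.

Next let $r\ge t$ and write $\zeta_x=\zeta_{r,x}$ and $D=D_t$. We estimate $[\zeta_{x'},D]\zeta_xG$ by Lemma~\ref{comm} if $|x'-x|<8\kappa_2r$. Otherwise it equals $\zeta_{x'}D\zeta_xG$ and we use Lemma~\ref{tail}. Thus
\begin{equation}\label{sumcomm}
\sum_{x\in\Lambda_r}w_x\|[\zeta_x,D]G\|_2\le C(t/r)^{2\nu}\|G\|_{X(r,y)} .
\end{equation}

\step2 Let $N\in\{1,2,4,\dots\}$ and take $r=tN^{1/(2\nu)}$, so that $(t/r)^{2\nu}=1/N$. One has
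\begin{equation}\label{duh}
\zeta_xe^{i\theta D}=e^{i\theta D}\zeta_x+i\int_0^\theta e^{i(\theta-\tau)D}[\zeta_x,D]e^{i\tau D}\,d\tau .
\end{equation}
The group is unitary on $L^2$. So \eqref{sumcomm} and Gronwall's lemma give
\begin{equation}\label{group}
\|e^{i\tau D}G\|_{X(r,y)}\le C\|G\|_{X(r,y)}\qquad(|\tau|\le2N).
\end{equation}

\step3 Assume that $\|\phi\|_{C^s}=1$. Regard $[0,1]$ as an arc of the unit circle and expand $\phi(\xi)=\sum_kc_ke^{ik\xi}$. For $\tau\ge0$ set
\[
\phi_{N,\tau}(\xi)=\sum_{N\le k<2N,\ k>\tau}c_ke^{ik\xi}.
\]
This is the convolution of $\phi$ with a modulated Dirichlet kernel. The kernel has $L^1$-norm at most $C\log(2N)$ and annihilates trigonometric polynomials of degree less than $N$. Hence $\|\phi_{N,\tau}\|_\infty\le CN^{-s}\log(2N)$ by Jackson's theorem. It follows from \eqref{duh} that
\[
\zeta_x\phi_{N,0}(D)=\phi_{N,0}(D)\zeta_x+i\int_0^{2N}\phi_{N,\tau}(D)e^{-i\tau D}[\zeta_x,D]e^{i\tau D}\,d\tau .
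\]
We bound the factors $\phi_{N,\tau}(D)e^{-i\tau D}$ on $L^2$ by the spectral theorem. Then \eqref{sumcomm} and \eqref{group} yield
\[
\|\phi_{N,0}(D)G\|_{X(r,y)}\le CN^{-s}\log(2N)\|G\|_{X(r,y)} .
\]
By \eqref{Xscale}, the norm of $\phi_{N,0}(D)$ on $X(t,y)$ is at most $CN^{\gamma-s}\log(2N)$, which is summable over $N$. The terms with $k<0$ are treated in the same way, and $|c_0|\le1$.
\end{proof}

\section{A multiplier theorem for the Stokes operator}\label{Smult}

We now construct the factorization \eqref{fact}.

\begin{theorem}\label{thK}
There is a linear map $F\mapsto K_F$ from the bounded continuous functions on $(0,\infty)$ into the bounded operators on $L^2(\Om,\CC^d)$ such that $F(A)\PP=\PP K_F$,
\[
\|K_F\|_{2\to2}\le C\|F\|_\infty\qquad\text{and}\qquad\|K_F\|_{L^1\to L^{1,\infty}}\le C\|F\|_{(s)}
\]
for every $s>d/2$.
\end{theorem}

We keep the notation of Section~\ref{Soff}. For $b\in L^2$ let $[b]_t$ be the supremum of $|(b,v)|$ over all $v\colon\RR^d\to\CC^d$ which vanish outside $\Om$ and satisfy $|v|\le1$ and $|v(x)-v(x')|\le(|x-x'|/t)^\mu$. Then
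\begin{equation}\label{b1}
[b]_t\le\int|b|\min(1,\delta/t)^\mu\le\|b\|_1 .
\end{equation}
If $b$ is supported in $\Om(y,r)$ and $\int b=0$, then also
\begin{equation}\label{b2}
[b]_t\le(r/t)^\mu\|b\|_1 .
\end{equation}

\begin{lemma}\label{rep}
Let $t\in(0,1]$ and $y\in\Om$, and let $b\in L^2$ be supported in $\Om(y,t)$. Then
\[
\|Q_tR_tb\|_{X(t,y)}\le Ct^{-d/2}[b]_t .
\]
Moreover, $R_t^2b=\PP m$ for some $m\in L^2$ with $\|m\|_1\le C\|b\|_1$.
\end{lemma}

\begin{proof}
Let $v\in D(A)$, so that $-\Delta v+\nabla\pi=Av$ for some $\pi\in L^2$. Set $U=U(y,2t)$ and
\[
N(v)=\|v\|_U+t\|\nabla v\|_U+\|v+t^2Av\|_U .
\]
Normalize $\pi$ by $\pi_U=0$. Then $t\|\pi\|_U\le CN(v)$ by \eqref{necas}. Let $\chi\in C_c^\infty(B(y,2t))$ be a standard cut-off function which equals $1$ on $B(y,t)$. The function
\[
g=-\Delta(\chi v)+\nabla(\chi\pi)=\chi Av-2(\nabla v)\nabla\chi-v\Delta\chi+\pi\nabla\chi
\]
is supported in $B(y,2t)$ and $\|g\|_2\le Ct^{-2}N(v)$. Since $q\le6$, the Sobolev inequalities give
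\[
\|g\|_{W^{-1,q}}+\|\nabla\chi\cdot v\|_q\le Ct^{-\mu-d/2}N(v).
\]
By (F5) and Morrey's inequality, the $C^\mu(\RR^d)$-seminorm of $\chi v$ has the same bound. As $\chi v$ is supported in $B(y,2t)$, we also obtain $\|\chi v\|_\infty\le Ct^{-d/2}N(v)$. Hence
\[
|(b,v)|=|(b,\chi v)|\le Ct^{-d/2}[b]_t\,N(v).
\]
By the Riesz representation theorem there are $f_0$, $f_1$ and $G$, supported in $U$ and with $L^2$-norms at most $Ct^{-d/2}[b]_t$, such that
\[
(b,v)=(f_0,v)+(G,t\nabla v)+(f_1,v+t^2Av)\qquad(v\in D(A)).
\]
Taking $v=R_t\psi$ with $\psi\in L^2$ gives $R_tb=R_tf_0+Q_t^*G+\PP f_1$. Therefore, by \eqref{alg},
\begin{align*}
Q_tR_tb&=(I-D_t)Q_tf_0+(D_t-D_t^2)G+Q_tf_1,\\
R_t^2b&=R_t(f_0+f_1)+Q_t^*\big((I-D_t)G-Q_tf_0\big).
\end{align*}
The first assertion follows from Theorem~\ref{thD}. The second identity exhibits $R_t^2b$ as a solution whose data have $X(t,y)$-norm at most $Ct^{-d/2}\|b\|_1$. By Theorem~\ref{thD}, the field $m$ of Lemma~\ref{lift} satisfies the same bound, and \eqref{XLp} completes the proof.
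\end{proof}

Several times we use the following splitting. If $b$ is supported in $\Om(y,r)$ and $t\le r$, then $b$ is a finite sum of disjointly supported functions $b_{y'}$, where $y'\in\Om(y,r)$ and $b_{y'}$ is supported in $\Om(y',t)$. Fix $p_0\in(1,2)$ with $d/p_0'<\eps$.

\begin{lemma}\label{scales}
Let $T=\sum_{j\ge0}T_j$, with strong convergence on $L^2$. Suppose that
\[
\|T_jb\|_{X(t,y)}\le Mt^{-d/2}[b]_t
\]
whenever $t=2^{-j}$, $y\in\Om$ and $b\in L^2$ is supported in $\Om(y,t)$. Then
\begin{equation}\label{outside}
\big\|(1+|\cdot-y|/r)^\eps\,Tb\big\|_{L^{p_0}(\Om\setminus B(y,2r))}\le CMr^{-d/p_0'}\|b\|_1
\end{equation}
for all $b\in L^2$ supported in $\Om(y,r)$ with $\int b=0$. Moreover,
$\|T\|_{L^1\to L^{1,\infty}}\le C(\|T\|_{2\to2}+M)$.
\end{lemma}

\begin{proof}
Let $I_j$ be the left hand side of \eqref{outside} with $T_j$ in place of $T$, and let $t=2^{-j}$. If $t\ge r$, then \eqref{XLp} and \eqref{b2} give
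\[
I_j\le CM(t/r)^\eps\,t^{-d/p_0'}[b]_t\le CM(r/t)^{\mu-\eps}\,r^{-d/p_0'}\|b\|_1 .
\]
If $t<r$, then we split $b$. For $|x-y|\ge2r$ one has $1+|x-y|/r\le3(t/r)(1+|x-y'|/t)$. So \eqref{XLp} and \eqref{b1} give
\[
I_j\le CM(t/r)^{\eps-d/p_0'}\,r^{-d/p_0'}\|b\|_1 .
\]
Summation over $j$ proves \eqref{outside}. Now apply Theorem~\ref{crit} with $S=I$ and $a=\one_{\Om\setminus B(y,2r)}Tb$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thK}]
Denote by $M_tG$ and $\Phi_tG$ the fields $m$ and $\Phi$ of Lemma~\ref{lift} for the data $(0,G)$. Then $\PP M_t=Q_t^*$ and $M_t=t\Div\Phi_t$. The operators $M_t$, $t\nabla M_t$ and $\Phi_t$ are uniformly bounded on $L^2$ and, by Theorem~\ref{thD}, on $X(t,y)$.

\step1 Let $j\ge0$ and $t=2^{-j}$. Set $F_j(\la)=\varphi(t^2\la)F(\la)$. Then $F(A)=\sum_{j\ge0}F_j(A)$ strongly, because $A\ge I$. Define $\phi_j$, with support in $[\frac15,\frac45]$, by
\[
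\xi(1-\xi)^2\phi_j(\xi)=F_j(\la),\qquad\xi=\frac{t^2\la}{1+t^2\la},
\]
and set
\[
Z_j=\phi_j(D_t)Q_tR_t\qquad\text{and}\qquad K_j=M_tZ_j .
\]
By \eqref{alg} one has $Z_j=Q_tR_t\,\phi_j(I-R_t)$. Hence
\[
\PP K_j=Q_t^*Z_j=(I-R_t)R_t^2\,\phi_j(I-R_t)=F_j(A)\PP,
\]
and the spectral theorem gives $\sum_j\|Z_jf\|_2^2\le C\|F\|_\infty^2\|f\|_2^2$.

\step2 Let $\vartheta_t=\min(1,\delta/t)$. If $\psi\in L^2$ and $\vartheta_t\psi\in H^1_0$, then
\begin{equation}\label{parts}
(M_tG,\psi)=(M_tG,(1-\vartheta_t)\psi)-t\,(\Phi_tG,\nabla(\vartheta_t\psi)).
\end{equation}
Take $\psi=M_{t'}G'$ with $t\le t'\le1$. By the trace inequality in (F2),
\[
|(M_tG,M_{t'}G')|\le C\|G\|_2\big(\|\psi\|_{\{\delta<t\}}+t\|\nabla\psi\|_2\big)\le C(t/t')^{1/2}\|G\|_2\|G'\|_2 .
\]
Therefore $\|\sum_jM_{2^{-j}}G_j\|_2^2\le C\sum_j\|G_j\|_2^2$. So $K_F=\sum_{j\ge0}K_j$ converges strongly, $\|K_F\|_{2\to2}\le C\|F\|_\infty$ and $\PP K_F=F(A)\PP$. The construction is linear in $F$ and does not depend on $s$.

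\step3 Let $b$ be supported in $\Om(y,t)$, where $t=2^{-j}$. Theorem~\ref{thD} and Lemma~\ref{rep} give
\begin{equation}\label{piece}
\|K_jb\|_{X(t,y)}+\|\Phi_tZ_jb\|_{X(t,y)}\le C\|\varphi\,F(4^j\cdot)\|_{C^s}\,t^{-d/2}[b]_t .
\end{equation}
The weak type estimate now follows from Lemma~\ref{scales}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thA}]
The case $p=2$ is trivial. Let $p\in(1,2)$, set $\theta=\frac2p-1$ and let $s>\theta d/2$. Choose a non-integer $s_1>\max(s,d/2)$ with $\theta s_1<s$. Assume that $\|F\|_{(s)}=1$. Then $F\circ\exp$ is bounded in $C^s(\RR)$. Its Littlewood--Paley decomposition gives $F=\sum_{n\ge0}F^{(n)}$ with
\[
\|F^{(n)}\|_\infty\le C2^{-ns}\qquad\text{and}\qquad\|F^{(n)}\|_{(s_1)}\le C2^{n(s_1-s)} .
\]
By Theorem~\ref{thK} and Marcinkiewicz interpolation, $\|K_{F^{(n)}}\|_{p\to p}\le C2^{n(\theta s_1-s)}$. Hence $\|K_F\|_{p\to p}\le C$. If $\PP$ is bounded on $L^p$, then so is $F(A)\PP=\PP K_F$.

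Without any assumption on $\PP$, let $f\in L^{p'}_\sigma$ and $b\in L^2$. Since $\PP f=f$,
\begin{equation}\label{dual}
(F(A)f,b)=(f,\PP K_{\overline F}\,b)=(f,K_{\overline F}\,b).
\end{equation}
Thus $\|F(A)f\|_{p'}\le C\|f\|_{p'}$, which is the assertion for the exponent $p'>2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thB}]
Let $f\in L^\infty_\sigma$. After splitting $b$, we obtain from \eqref{piece} and \eqref{XLp} that $\|K_j\|_{1\to1}\le C\|\varphi\,F(4^j\cdot)\|_{C^s}$. So \eqref{dual} gives
\begin{equation}\label{sumj}
\|H(A)f\|_\infty\le C\sum_{j\ge0}\|\varphi\,H(4^j\cdot)\|_{C^s}\,\|f\|_\infty
\end{equation}
for every bounded continuous $H$. Next, $\|R_t^2f\|_\infty\le C\|f\|_\infty$ for all $t>0$. For $t\le1$ this follows from Lemma~\ref{rep}, since $(R_t^2f,b)=(f,m)$. For $t>1$ it follows from \eqref{sumj}.

Set $H_0(\la)=e^{-\la}F(\la)-F(0)(1+\la)^{-2}$. Since $H_0(0)=0$ and $s>1$, one has $\|\varphi\,H_0(c\,\cdot)\|_{C^s}\le C\min(c,c^{-2})\|F\|_{C^s}$ for all $c>0$. It remains to apply \eqref{sumj} to $H=H_0(\tau\,\cdot)$. For the last assertion take $\tau=\operatorname{Re}z$ and $F(\la)=e^{-i\la\operatorname{Im}z/\tau}$.
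\end{proof}

\begin{remark}
On no domain does the estimate of Theorem~\ref{thA} hold with $s<d\,|\frac1p-\frac12|$. This follows by transplantation, as in \cite{KST}. Suppose that the estimate holds and that $0\in\Om$. Then it holds on $n\Om$ with the same constant. Solenoidal test functions are dense among the solenoidal fields in $H^1(\RR^d)$, so the projections $\Pi_1$ for $n\Om$ converge strongly to the one for $\RR^d$. By Fatou's lemma, $\|F(-\Delta)f\|_p\le C\|F\|_{(s)}\|f\|_p$ on $\RR^d$ for all $F\in C_c^\infty(0,\infty)$ and all solenoidal test functions $f$. The inequality extends to curls of Schwartz functions.

Let $f\ne0$ be such a curl, with Fourier transform supported in $\{1\le|\xi|\le2\}$. Take $F(\la)=\psi(\la)e^{\pm i\tau\la}$, where $\psi\in C_c^\infty(0,\infty)$ equals $1$ on $[1,4]$, and apply the inequality to $f$ and to $e^{i\tau\Delta}f$. For large $\tau$ one has $\|F\|_{(s)}\le C\tau^s$ and $\|e^{i\tau\Delta}f\|_p\approx\tau^{d/p-d/2}$. Hence $s\ge d\,|\frac1p-\frac12|$.
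\end{remark}

\begin{examples}
Let $p$ and $s$ be as in Theorem~\ref{thA}.

\smallskip\noindent{\it Imaginary powers.}
The norm of $A^{i\tau}$ on $L^p_\sigma$ is at most $C(1+|\tau|)^s$ for all $\tau\in\RR$. By Cauchy's estimates, $A$ has a bounded $H^\infty$-calculus on $L^p_\sigma$ for every positive angle.

\smallskip\noindent{\it Eigenfunction expansions.}
Let $(w_k)$ be an orthonormal basis of $L^2_\sigma$ with $Aw_k=\la_kw_k$. The Bochner--Riesz means
\[
\sum_{\la_k<L}(1-\la_k/L)^s\,(f,w_k)\,w_k
\]
are bounded on $L^p_\sigma$, uniformly in $L$. They converge to $f$ in $L^p$ for every $f\in L^p_\sigma$. Indeed, they converge in $D(A)$ if $f\in D(A)$, and $D(A)\subset L^\infty$ by (F5). If $s>d/2$, then they are uniformly bounded on $L^\infty_\sigma$. We do not claim that the order is optimal for these particular multipliers.

\smallskip\noindent{\it The Stokes semigroup.}
By Theorem~\ref{thB} and the Laplace transform along rays, $\|\la(\la+A)^{-1}f\|_\infty\le C\|f\|_\infty$ for all $f\in L^\infty_\sigma$. The constant is uniform for $\la$ in any closed sector which omits the negative real axis. The semigroup is strongly continuous on the closure of $D(A)$ in $L^\infty$, and holomorphic there in the whole right half-plane.
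\end{examples}

\section{Weak type estimates and Riesz transforms}\label{Sweak}

A product of two operators of weak type $(1,1)$ need not be of weak type $(1,1)$, so Theorem~\ref{thC}(a) does not follow from \eqref{fact} alone. We obtain it from Theorem~\ref{crit} with $S=\PP$.

\begin{theorem}\label{thW}
Suppose that
\begin{equation}\label{lip}
\|\nabla h\|_{L^\infty(\Om(y,r))}\le Cr^{-d/2}\|\nabla h\|_{\Om(y,2r)}
\end{equation}
for all $y\in\Om$, $r>0$ and all Neumann solutions $h$ in $B(y,2r)$. Let $s>d/2$. Then $\|F(A)\PP\|_{L^1\to L^{1,\infty}}\le C\|F\|_{(s)}$.
\end{theorem}

Condition \eqref{lip} holds on $C^{1,a}$-domains by the Schauder estimates for the conormal problem \cite{Lie}, and on convex domains by \cite{BL}. It allows us to replace a singular source by a regular one which creates the same flow at a distance.

\begin{lemma}\label{sweep}
Assume \eqref{lip}. Let $k\in L^2$ be supported in $\Om(y,3r)$. Suppose that
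\[
|(k,\nabla h)|\le\Theta\,\|\nabla h\|_{L^\infty(\Om(y,4r))}
\]
for every harmonic function $h$ on $\Om(y,4r)$ with bounded gradient. Then there is an $a$ supported in $\Om(y,8r)$ such that $\|a\|_2\le C\Theta r^{-d/2}$ and $\PP k=\PP a$ on $\Om\setminus B(y,8r)$.
\end{lemma}

\begin{proof}
Let $g\in L^2$ vanish on $\Om(y,8r)$. Then $\PP g=g+\nabla h$, where $h$ is a Neumann solution in $B(y,8r)$. Hence $|(k,\PP g)|\le C\Theta r^{-d/2}\|\PP g\|_{\Om(y,8r)}$. Let $a$ be the orthogonal projection of $k$, in $L^2(\Om(y,8r))$, onto the closure of the space of restrictions of these fields $\PP g$. Then $\|a\|_2\le C\Theta r^{-d/2}$, and $(\PP k-\PP a,g)=0$ for all such $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thW}]
Assume that $\|F\|_{(s)}=1$. Let $y\in\Om$ and $r\in(0,1]$, and let $b\in L^2$ be supported in $\Om(y,r)$ with $\int b=0$.

\step1 Lemma~\ref{sweep} applies to $k=b$ with $\Theta=\|b\|_1$. By Theorem~\ref{crit} with $T=S=\PP$ and $p=2$, the projection $\PP$ is of weak type $(1,1)$. Hence it is bounded on $L^{p_0}$.

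\step2 Let $\chi\in C_c^\infty(B(y,3r))$ be a standard cut-off function which equals $1$ on $B(y,2r)$. We show that Lemma~\ref{sweep} applies to $k=\chi K_Fb$ with $\Theta=C\|b\|_1$. Let $h$ be harmonic with $|\nabla h|\le1$ on $\Om(y,4r)$ and set $\psi=\chi\nabla h$. Then $|\psi|\le1$ and, by interior estimates, $|\nabla\psi|\le C(r^{-1}+\delta^{-1})$. Moreover, $(k,\nabla h)=\sum_j(K_jb,\psi)$.

Let $t=2^{-j}$. If $t\ge r$, then $|(K_jb,\psi)|\le C(r/t)^\mu\|b\|_1$ by \eqref{piece}, \eqref{XLp} and \eqref{b2}. The sum of these terms is at most $C\|b\|_1$.

Let $t<r$. Since $\vartheta_t\psi\in H^1_0$, we can use \eqref{parts} and obtain
\[
|(K_jb,\psi)|\le C\int_\Om\big(|K_jb|+|\Phi_tZ_jb|\big)\Big(\frac tr+\frac t{t+\delta}\Big).
\]
Split $b$ into the pieces $b_{y'}$. For all $x\in\Om$ and $z\in\Om(y',t)$ one has
\[
\frac t{t+\delta(x)}\le\Big(\frac t{t+\delta(x)}\Big)^\eps\le\Big(\frac{2t}{t+\delta(z)}\Big)^\eps\Big(1+\frac{|x-y'|}t\Big)^\eps .
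\]
Therefore \eqref{piece}, \eqref{XLp} and \eqref{b1} give
\[
|(K_jb,\psi)|\le C\int_\Om|b(z)|\Big(\frac tr+\Big(\frac t{t+\delta(z)}\Big)^\eps\min\Big(1,\frac{\delta(z)}t\Big)^\mu\Big)\,dz .
\]
The sum of the factor in brackets over all $t=2^{-j}<r$ is bounded uniformly in $z$. So $|(k,\nabla h)|\le C\|b\|_1$.

\step3 Let $a_0$ be the function which Lemma~\ref{sweep} associates with $k$, and set
\[
a=a_0+(1-\chi)K_Fb .
\]
By Theorem~\ref{thK},
\[
F(A)\PP b=\PP k+\PP\big((1-\chi)K_Fb\big)=\PP a\qquad\text{on }\Om\setminus B(y,8r).
\]
Both summands of $a$ satisfy \eqref{mol} with $p=p_0$, $\eta=\eps$ and $W=C$. For $a_0$ this is H\"older's inequality, and for the other one it is \eqref{outside}. Now apply Theorem~\ref{crit} with $T=F(A)\PP$ and $S=\PP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thC}]
Part (a) is contained in Theorem~\ref{thW}. For (b) note that $\nabla A^{-1/2}$ is an isometry on $L^2_\sigma$. So $\nabla A^{-1/2}\PP$ is the strong sum of the operators $T_j=\nabla A^{-1/2}\varphi(4^{-j}A)\PP$ with $j\ge0$. Define a smooth function $\phi$, supported in $[\frac15,\frac45]$, by
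\[
\phi\Big(\frac\la{1+\la}\Big)=(1+\la)^2\la^{-1/2}\varphi(\la).
\]
Then $T_j=Q_tR_t\,\phi(I-R_t)=\phi(D_t)Q_tR_t$ with $t=2^{-j}$. By Theorem~\ref{thD} and Lemma~\ref{rep}, the $T_j$ satisfy the assumption of Lemma~\ref{scales}. This gives the weak type estimate, and interpolation gives the bounds on $L^p$.
\end{proof}

\end{document}
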